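# Khovanov homology detects every torus link T(2,2n) and infinitely many hyperbolic links

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Khovanov homology detects the torus link T(2,2n) for every n. This was known for |n| ≤ 5. We also prove that it detects the pretzel link P(−2,3,2k) for every k ≥ 2; these links are hyperbolic for k ≥ 4. The starting point is a sharp lower bound for the rank of Khovanov homology, obtained from twisted link Floer homology by the method of Hedden and Ni.

## 1. Introduction

Khovanov and Floer homology are taken over $\mathbb F=\mathbb Z/2$. We say that $Kh$ *detects* an oriented link $L_0$ if every oriented link with the same bigraded Khovanov homology is isotopic to $L_0$. Detection over $\mathbb F$ implies detection over $\mathbb Z$.

**Previous results.** Khovanov homology (over $\mathbb F$ or $\mathbb Z$) was known to detect $T(2,2n)$ in these cases:

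- $n=0$, by Hedden–Ni [HN] with Kronheimer–Mrowka [KM];
- $|n|=1$, by Baldwin–Sivek–Xie [BSX];
- $|n|=2$, by Xie–Zhang [XZ2];
- $|n|=3$, by Martin [Ma];
- $|n|=4,5$, by Binns–Dey [BD].

It also detects finitely many other small knots and links, among them the trefoils [BS], the figure-eight knot [BDLLS], the cinquefoils [BHS] and L7n1 [LXZ]. The known results on infinite families concern split or composite links: unlinks [BaS] and forests of unknots [XZ1]. To my knowledge, no infinite family of non-split prime links was known to be detected.

**New results.**

**Theorem A.** *Khovanov homology detects $T(2,2n)$ for every $n$.*

**Theorem B.** *Khovanov homology detects the pretzel link $P(-2,3,2k)$ for every $k\ge2$. In particular, it detects infinitely many hyperbolic links.*

Both theorems hold for all orientations and for the mirror images. Our method does not apply to the knots $T(2,2n+1)$.

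Write $\|\Delta_L\|$ for the sum of the absolute values of the coefficients of the multivariable Alexander polynomial, and $\widetilde{Kh}$ for reduced Khovanov homology.

**Theorem C.** *If $L$ has $\ell\ge2$ components, then*
$$\dim\widehat{HFL}(L)\ge2^\ell\|\Delta_L\|\qquad\text{and}\qquad\dim\widetilde{Kh}(L)\ge2\|\Delta_L\|.$$
*In particular, $\dim\widetilde{Kh}(L)\ge2|\mathrm{lk}(L)|$ when $\ell=2$.*

The Euler characteristic of $\widehat{HFL}$ gives only the bound $\|\Delta_L\prod(1-t_i)\|$, in which terms can cancel.

**Method.** Hedden and Ni [HN] pass from a rank bound to twisted coefficients, where Floer homology simplifies, using the universal coefficient theorem. They then use Thurston norm and fibredness detection to reduce to torus bundles. We follow the same route for link exteriors. Twisting gives Theorem C, and the links of Theorems A and B attain equality in it. Equality, together with a deformation argument that identifies the components, produces an annulus or a fibration by twice-punctured tori.

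## 2. Results used

The symbol $\doteq$ means equality up to a signed monomial.

### Khovanov homology

The bigrading is $(h,q)$, and $\delta=q/2-h$. Let $C$ and $\widetilde C$ be the unreduced and reduced Bar-Natan complexes over $\mathbb F[H]$. They are defined by the Frobenius algebra $\mathbb F[H][X]/(X^2+HX)$, and $H$ has bidegree $(0,-2)$.

**(K1)** $Kh\cong\widetilde{Kh}\{1\}\oplus\widetilde{Kh}\{-1\}$ [Sh], so $Kh$ determines $\widetilde{Kh}$. It also determines the Jones polynomial $J_L$. We have $J_L(1)=(-2)^{\ell-1}$, and $J_L'(1)=-3\,\mathrm{lk}(L)$ if $\ell=2$ [Mu].

**(K2)** A knot with $\dim\widetilde{Kh}=1$ is the unknot [KM]. A knot with $\dim\widetilde{Kh}=3$ is a trefoil [BS].

**(K3)** $C\cong\widetilde C\{1\}\oplus\widetilde C\{-1\}$ [Wi]. At $H=1$, the homology of $\widetilde C$ has dimension one for a knot. For a two-component link it has two generators, in degrees $h=0$ and $h=2\,\mathrm{lk}(L)$ [Tu].

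### Link Floer homology

Take an admissible Heegaard diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ with basepoints $w_i,z_i$ for the component $K_i$. Over $\mathbb F[u_1,v_1,\dots,u_\ell,v_\ell]$ put
$$\partial\mathbf x=\sum_{\mathbf y}\ \sum_{\phi\in\pi_2(\mathbf x,\mathbf y),\,\mu(\phi)=1}\#\widehat{\mathcal M}(\phi)\prod_i u_i^{n_{w_i}(\phi)}v_i^{n_{z_i}(\phi)}\,\mathbf y .$$
Setting all variables to zero and taking homology gives $\widehat{HFL}(L)$ [OS1]. It has Maslov grading $M$ and Alexander gradings $A_i$, and we put $\delta=M-\sum A_i$.

**(F1)** [OS1] For $\ell\ge2$ the graded Euler characteristic is $\doteq\Delta_L\prod(1-t_i)$. The Alexander support is symmetric about $0$. Reversing $K_i$ negates $A_i$.

**(F2)** [OS1, §7] Let $\ell=2$ and $\{i,j\}=\{1,2\}$. Set $v_j=1$ and the other variables to $0$. The homology is $\widehat{HFK}(K_i)\otimes(\mathbb F_{M=0}\oplus\mathbb F_{M=-1})$, with $A_i$ raised by $\mathrm{lk}/2$. Using $u_j=1$ instead amounts to reversing $K_j$, and the shift in $A_i$ is then $-\mathrm{lk}/2$.

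**(F3)** Let $L$ be non-split, and let $\psi$ be a first cohomology class of its exterior. The width of the Alexander support in the direction $\psi$ is the Thurston norm of $\psi$ plus $\sum|\psi(\mu_i)|$, where $\mu_i$ are the meridians [OS2]. The top value of $\sum A_i$ is $(\ell-\chi)/2$, where $\chi$ is the maximal Euler characteristic of a Seifert surface [N1]. If the group in that grading has dimension one, then $L$ is fibred [N2, Ju].

**(F4)** Nahm [Na, Theorem 1.2 and Corollary 1.4] constructs a spectral sequence from $\widetilde{Kh}$ of the mirror of $L$ to the reduced unoriented link Floer homology of $L$. It respects relative $\delta$-gradings and gives
$$\dim\widehat{HFL}(L)\le2^{\ell-1}\dim\widetilde{Kh}(L).\tag{1}$$
Over $\mathbb Q$, this inequality is due to Dowlin [Do].

For $\ell=2$, the target of the spectral sequence is the homology of the complex with $u_1=v_1=0$ and $u_2=v_2$. Multiplication by $u_2$ has $\delta$-degree $-1$, as does $\partial$, and its cone computes $\widehat{HFL}(L)$. If (1) is an equality, the spectral sequence collapses and $u_2$ acts as zero on homology. In that case the $\delta$-graded dimensions of $\widehat{HFL}(L)$ are twice those of $\widetilde{Kh}(L)$, up to an overall shift and sign of $\delta$.

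## 3. Twisted coefficients

Write $N=\widehat{HFL}(L)$ and expand
$$\partial=\partial_0+\sum_i(u_i\Phi_i+v_i\Psi_i)+(\text{higher order terms}).$$
The map $\Phi_i$ raises $A_i$ and $M$ by one, and $\Psi_i$ lowers both by one. The equation $\partial^2=0$ shows that they act on $N$, and that
$$\Phi_i\Psi_i+\Psi_i\Phi_i=0\quad\text{on }N.\tag{2}$$

Twisting turns (2) into a Clifford relation. Clifford relations arising from extra basepoints appear in [BLS, LC]. The twist below is the one underlying Ni's homological action [N3].

**Proposition 1.** *Let $\ell\ge2$. There is a multigraded vector space $W$ with graded Euler characteristic $\doteq\Delta_L$ such that, in every multigrading $(M,A_1,\dots,A_\ell)$,*
$$\dim N\ \ge\ \dim\big(W\otimes\Lambda^*(\Phi_1,\dots,\Phi_\ell)\big).$$

*Proof.* Choose nonzero integers $m_i$ with $\sum m_i=0$, and a generic 1-chain $\gamma$ in $\Sigma$ with $\partial\gamma=\sum m_iw_i$. For a class $\phi$, let $a(\phi)$ be the intersection number of $\gamma$ with the $\boldsymbol\alpha$-part of the boundary of the domain of $\phi$. This is additive under juxtaposition. Define $\partial_t$ over the field $\mathbb F(t)$ by inserting the weight $t^{a(\phi)}$ in the formula for $\partial$.

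Let $\mathcal A_i$ and $\mathcal B_i$ be the components of $\Sigma\setminus\boldsymbol\alpha$ and $\Sigma\setminus\boldsymbol\beta$ containing $w_i,z_i$. The proof of $\partial^2=0$ in [OS1, §§4–6] treats each index-two class separately. The number of broken flow lines in such a class is even, except for the classes in $\pi_2(\mathbf x,\mathbf x)$ with domain $\mathcal A_i$ or $\mathcal B_i$. For those, boundary degenerations make it odd.

We have $a(\mathcal A_i)=\pm m_i$ and $a(\mathcal B_i)=0$. Therefore
$$\partial_t^2=\sum_i(1+t^{\pm m_i})\,u_iv_i\cdot\mathrm{id}.\tag{3}$$

Expand $\partial_t$ in the variables as before. Its constant term is a differential; call the homology $N_t$. The linear terms of (3) show that the twisted maps $\Phi_i,\Psi_i$ act on $N_t$. The quadratic terms show that on $N_t$ they square to zero and commute with each other, except that
$$\Phi_i\Psi_i+\Psi_i\Phi_i=1+t^{\pm m_i}\ne0 .$$
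Hence $N_t=\ker\Psi_i\oplus\Phi_i(\ker\Psi_i)$, and $\Phi_i$ is injective on $\ker\Psi_i$. The operators with other indices preserve this splitting. By induction,
$$N_t\cong W\otimes\Lambda^*(\Phi_1,\dots,\Phi_\ell),\qquad W=\bigcap_i\ker\Psi_i .$$

The groups $N_t$ and $N$ have the same graded Euler characteristic, so (F1) gives $\chi(W)\doteq\Delta_L$. Both come from one finite free complex over $\mathbb F[t^{\pm1}]$, by passing to $\mathbb F(t)$ or by setting $t=1$. The universal coefficient theorem gives $\dim N\ge\dim N_t$ in each multigrading. ∎

*Proof of Theorem C.* Since $\dim W\ge\|\Delta_L\|$, Proposition 1 gives the first inequality, and (1) gives the second. For $\ell=2$, the Torres formula gives $|\Delta_L(1,1)|=|\mathrm{lk}(L)|$. ∎

## 4. Identifying the components

### The model links

Let $T_n$, for $n\ge1$, be the closure of $\sigma_1^{2n}$. Let $P_n=P(-2,3,2n-2)$, for $n\ge3$, be the closure of $\sigma_1^{2n-2}\sigma_2\sigma_1^3\sigma_2$. Both have two components and linking number $n$. Both are invertible, since each braid word read backwards is a cyclic permutation of itself.

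It suffices to detect these oriented links. Indeed, $T(2,0)$ is the known case of the unlink, mirroring dualizes $Kh$, and reversing one component shifts the bigrading by an amount determined by the linking number.

**Lemma 2.** *Each of $\widetilde{Kh}(T_n)$ and $\widetilde{Kh}(P_n)$ has a basis $g_0,g_2,g_3,\dots,g_{2n}$, with $g_h$ in bidegree $(h,\ q_0+2h-2e_h)$.*

- *For $T_n$, we have $q_0=2n-1$ and all $e_h=0$.*
- *For $P_n$, we have $q_0=2n+1$, with $e_h=0$ for $h\in\{0,2,3,5\}$ and $e_h=1$ otherwise.*

*Proof.* The case of $T_n$ is standard. Let $R_m$ be the closure of $\sigma_1^m\sigma_2\sigma_1^3\sigma_2$. Then $R_3=T(3,4)$, whose reduced homology is well known to have generators in bidegrees $(0,6)$, $(2,10)$, $(3,12)$, $(4,12)$, $(5,16)$.

For $m\ge4$, resolve a crossing of $\sigma_1^m$. The oriented resolution is $R_{m-1}$. The other resolution is an unknot diagram with $m+1$ negative crossings. So $\widetilde{Kh}(R_m)$ is $\widetilde{Kh}(R_{m-1})\{1\}$ plus one generator in bidegree $(m+2,3m+5)$, provided the connecting map vanishes.

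For $m=4$ it vanishes because (K3) forces homology in degree $h=6$. For $m\ge5$ it vanishes because, by induction, the only generator with $h=m+1$ has shifted quantum degree $3m+3$. ∎

From now on, $L=K_1\cup K_2$ has the Khovanov homology of $T_n$ (**case T**) or of $P_n$ (**case P**). By (K1) it does have two components, and $\mathrm{lk}(L)=n$.

### A two-variable deformation

We combine the Bar-Natan deformation with that of Batson–Seed [BaS]. Such deformations are studied under the name $y$-ification in [GH, Sa], and the obstruction argument below follows [GH]. Put $\kappa=q-h$.

**Lemma 3.** *For a two-component link there is a map $\eta$ on $\widetilde C$, of bidegree $(-1,-2)$, with $\eta^2=0$ and $d\eta+\eta d=0$. Up to an overall shift, there is a homotopy equivalence of $\kappa$-graded complexes over $\mathbb F[H]$*
$$(\widetilde C,\ d+\eta)\simeq\widetilde C(K_1)\otimes_{\mathbb F[H]}C(K_2).$$

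*Proof.* Write $d=\sum d_c$, where $d_c$ is the saddle from the 0-resolution to the 1-resolution at the crossing $c$. Let $\eta_c$ be the reverse saddle. Let $\eta$ be the sum of $\eta_c$ over all crossings between $K_1$ and $K_2$. The $\eta_c$ commute and square to zero, so $\eta^2=0$.

Colour the regions of the diagram as a checkerboard. For an edge $e$, let $y_e$ be multiplication at $e$ by $X$ or by $X+H$, according to the colour on the left of $e$. If $e,e'$ are consecutive edges of a strand through $c$, neck cutting gives
$$d\eta_c+\eta_cd=X_e+X_{e'}+H=y_e+y_{e'}.$$
Sum over all passages of $K_2$ through crossings. Self-crossings occur twice and the right side telescopes, so $d\eta+\eta d=0$.

Changing a crossing between $K_1$ and $K_2$ interchanges $d_c$ and $\eta_c$. This leaves $(\widetilde C,d+\eta)$ unchanged up to a shift in $\kappa$. So assume that $K_2$ lies above $K_1$, with the basepoint on $K_1$ at infinity. We can then slide $K_2$ off $K_1$ by Reidemeister II and III moves. It remains to check invariance under these moves.

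Let $\tau,\tau'$ be the complexes of the two tangles in such a move, in Bar-Natan's dotted cobordism category. Let $f_0:\tau\to\tau'$ be the usual homotopy equivalence [BN]. On both tangles, $d\eta+\eta d$ is the sum of the $y_e$ at the endpoints of the strands of $K_2$. This operator commutes with all morphisms.

As unoriented tangles, both sides of the move are braids, so their complexes are invertible up to homotopy under stacking. Thus $\mathrm{Hom}(\tau,\tau')$ is homotopy equivalent to the endomorphism complex of a trivial braid. In particular, it has no cohomology in negative homological degrees.

We now solve
$$df_k+f_kd=\eta f_{k-1}+f_{k-1}\eta\qquad(k\ge1)$$
inductively, with $f_k$ of bidegree $(-2k,-2k)$. The right side is a cycle, by the preceding equation, $\eta^2=0$, and the centrality of $d\eta+\eta d$. It has homological degree $1-2k<0$, so it is a boundary.

The finite sum $f=\sum f_k$ preserves $\kappa$ and commutes with $d+\eta$. Extend it by the identity outside the tangle. Let $\theta$ be a contraction of the undeformed cone of $f_0$. On the cone of $f$, the commutator of $\theta$ with the differential is the identity plus a map that strictly lowers $h$. It is therefore invertible, so this cone is contractible too. ∎

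**Proposition 4.** *In case T both components of $L$ are unknots. In case P one is an unknot and the other is the right-handed trefoil.*

*Proof.* Give a variable $s$ bidegree $(2,2)$, and consider $d+s\eta$ over $\mathbb F[H,s]$. Cancelling unit entries gives a homotopy equivalent free complex on $g_0,g_2,\dots,g_{2n}$. Call its differential $D$. Normalize $\kappa$ so that $\kappa(g_h)=h-2e_h$. A term $H^as^bg_{h'}$ in $Dg_h$ satisfies
$$h'=h+1-2b,\qquad\kappa(g_{h'})=\kappa(g_h)-1+2a.\tag{4}$$
In particular $Dg_0=0$. At $s=0$, $H=1$, only $g_0$ and $g_{2n}$ survive, by (K3). Hence $g_{2i+1}$ occurs in $Dg_{2i}$ for $1\le i<n$.

Now set $s=1$. The matrix of $D$ from $g_2,g_4,\dots,g_{2n-2}$ to the odd-indexed generators is triangular with nonzero diagonal. So over $\mathbb F(H)$ the image of $D$ contains all odd-indexed generators, and $D$ vanishes on them.

The homology modulo torsion is therefore free on $g_0$ and one more element $\xi$. Here $\xi$ is a homogeneous generator of the kernel of $D$ on the span of $g_2,g_4,\dots,g_{2n}$. It is not divisible by $H$, so it has the degree of one of these generators, and $\kappa(\xi)\ge2$. By Lemma 3 and (K3), the degrees of the two free generators differ by exactly 2. Thus
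$$\kappa(\xi)=2.$$

Let $2\le i\le n$ in case T, or $4\le i\le n$ in case P. We claim that $Dg_{2i}\not\equiv0\pmod H$. Otherwise, by (4), $D$ maps the span of $g_{2i},g_{2i+2},\dots,g_{2n}$ into the span of the odd-indexed generators with $\kappa>\kappa(g_{2i})$. These are $g_{2i+1},g_{2i+3},\dots,g_{2n-1}$, which are fewer in number. So the first span contains $\xi$, giving $\kappa(\xi)\ge4$. This contradiction proves the claim.

Finally set $H=0$. Let $p_j(z)$ be the $\kappa$-graded Poincaré polynomial of $\widetilde{Kh}(K_j)$. By Lemma 3, the homology has Poincaré polynomial $\doteq(1+z^2)p_1p_2$.

In case T the claim leaves only two generators. So $p_1p_2\doteq1$, and (K2) applies.

In case P the claim leaves six generators, in degrees $0,2,2,3,4,5$. The only further possible cancellation is $g_6\mapsto g_3$. It would leave $1+2z^2+z^5$, which is not divisible by $1+z^2$. Hence
$$p_1p_2\doteq1+z^2+z^3.$$
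By (K2), the components are an unknot and a trefoil. The right-handed trefoil has polynomial $\doteq1+z^2+z^3$, whereas the left-handed one has $\doteq1+z+z^3$. ∎

Label the components so that $K_1$ is an unknot.

## 5. The link Floer homology of L

Let $x,y$ be the Alexander variables of $K_1,K_2$. Proposition 1, Lemma 2 and (1) give
$$4n\le4\|\Delta_L\|\le4\dim W\le\dim N\le4n .$$
So equality holds throughout. Thus $W$ has $n$ generators, all of one Maslov parity, and $N$ has the same multigraded dimensions as $W\otimes\Lambda^*(\Phi_1,\Phi_2)$.

The Torres formula says that $\Delta_L(x,1)\doteq(1+x+\dots+x^{n-1})\Delta_{K_1}(x)$, and likewise for $y$. It follows that
$$\Delta_L\doteq\sum_{k=0}^{n-1}x^ky^{c_k},\qquad
\{c_0,\dots,c_{n-1}\}=\begin{cases}\{0,1,\dots,n-1\}&\text{in case T},\\ \{0\}\cup\{2,\dots,n-1\}\cup\{n+1\}&\text{in case P}.\end{cases}$$

After translating the Alexander gradings, $N$ is a sum of $n$ *squares* $Q_k$. The square $Q_k$ has one generator at each point of $\{k,k+1\}\times\{c_k,c_k+1\}$. These four generators have the same $\delta$-grading, which we call $\delta_k$.

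By (F4) and Lemma 2, all $\delta_k$ are equal in case T. In case P they take two adjacent values, with multiplicities $2$ and $n-2$.

**Lemma 5.** *For $1\le k\le n-1$, we have $|c_k-c_{k-1}|=1+|\delta_k-\delta_{k-1}|$.*

*Proof.* The column $A_1=k$ has four generators. Two of them, $a_0,a_1$, come from $Q_{k-1}$ and have heights $A_2=c_{k-1},c_{k-1}+1$. The other two, $b_0,b_1$, come from $Q_k$ and have heights $c_k,c_k+1$. Since $W$ lies in one Maslov parity, $a_0,b_1$ have one parity and $a_1,b_0$ have the other.

Setting $v_2=1$ or $u_2=1$ gives two spectral sequences starting from this column. Their first differentials are $\Psi_2$ and $\Phi_2$ respectively. Both converge to zero by (F2): since $K_1$ is unknotted, the limits lie in the extreme columns. In both, the $r$-th differential changes the Maslov parity, changes the height by $r$, and raises $\delta$ by $r-1$.

A differential between an $a$ and a $b$ must join $a_i$ to $b_i$, by parity. It then has $r=|c_k-c_{k-1}|$, and the lemma follows. If there is no such differential, convergence to zero forces $\Psi_2a_1=a_0$ and $\Phi_2a_0=a_1$, while $\Psi_2a_0=0$. Then $(\Phi_2\Psi_2+\Psi_2\Phi_2)a_0=a_0$, contradicting (2). ∎

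*Proof of Theorem A.* In case T, Lemma 5 gives $|c_k-c_{k-1}|=1$. The $c_k$ are distinct, so the sequence is monotone. After reversing one component if necessary, $k+c_k$ is constant. Then the symmetrized grading $A_1+A_2$ has top value $1$.

By (F3), this oriented link bounds a Seifert surface of Euler characteristic zero, without closed components. The surface is connected because the linking number is nonzero. So it is an annulus, and its core is unknotted by Proposition 4. Hence $L$ is $T(2,\pm2n)$ as an unoriented link.

Since $\mathrm{lk}(L)=n$, the oriented link $L$ is either $T_n$ or the mirror of $T_n$ with one component reversed. For $n=1$ these coincide. For $n\ge2$ the second has reduced homology in the degrees $2n-h$, for $h\in\{0,2,3,\dots,2n\}$. These include degree $1$, where $\widetilde{Kh}(L)$ vanishes. So $L=T_n$. ∎

**Lemma 6.** *In case P, $(c_0,\dots,c_{n-1})=(0,2,3,\dots,n-1,n+1)$.*

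*Proof.* By Lemma 5, consecutive $c_k$ differ by at most 2. So $0$ can be adjacent only to $2$, and $n+1$ only to $n-1$. Hence $0$ and $n+1$ are the two ends of the sequence.

The last column and the top row of $N$ each have dimension two. The top generator of $\widehat{HFK}$ has $M=0$ for both the unknot and the right-handed trefoil. So by (F2), this column and this row each have Maslov gradings $0,-1$.

Suppose $c_0=n+1$ and $c_{n-1}=0$. Then the generators at $(1,n+2)$ and $(n,1)$ both have $M=0$, so their $\delta$-gradings differ by 2. This is impossible. Therefore
$$c_0=0,\quad c_1=2,\quad c_{n-2}=n-1,\quad c_{n-1}=n+1,$$
which settles $n\le5$.

Let $n\ge6$. Lemma 5 gives $\delta_0\ne\delta_1$ and $\delta_{n-2}\ne\delta_{n-1}$. These two pairs use up the $\delta$-value of multiplicity two. So $\delta_2=\dots=\delta_{n-3}$, and $c_2,\dots,c_{n-3}$ lists $3,\dots,n-2$ monotonically. Since $c_2\le4$, the list is increasing unless $n=6$ and $c=(0,2,4,3,5,7)$.

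To exclude this case, write the Conway polynomial as
$$\nabla_L(t^{1/2}-t^{-1/2})=(t^{1/2}-t^{-1/2})f(t).$$
Then $f(t)\doteq\Delta_L(t,t)$, $f(t)=f(t^{-1})$ and $f(1)=\mathrm{lk}(L)$. Comparing the Jones and Conway skein relations at $t=-1$ gives
$$2f(-1)=\big[-t^{-1/2}J_L(t)\big]_{t=-1}.$$
For $n=6$, Lemma 2 evaluates the right side as $\sum_h(-1)^{e_h}=-4$. The exceptional sequence gives $f=t^{-6}+t^{-3}+2+t^3+t^6$, for which $2f(-1)=4$. ∎

## 6. Proof of Theorem B

In case P we have established the following.

> $(*)$ $K_1$ is unknotted, $K_2$ is the right-handed trefoil, $\mathrm{lk}(L)=n$, and
> $$\Delta_L\doteq1+\sum_{k=1}^{n-2}x^ky^{k+1}+x^{n-1}y^{n+1}.$$
> The Alexander-graded Poincaré polynomial of $\widehat{HFL}(L)$ is $\doteq(1+x)(1+y)\Delta_L$.

This applies to $P_n$ itself. We show that at most one unoriented link has an orientation satisfying $(*)$. That suffices: the linking number fixes the orientation up to overall reversal, and $P_n$ is invertible.

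### The case n = 3

The top $A_1$-grading has dimension two. By Martin's braid detection theorem [Ma, §2.3], $K_2$ is a closed 3-braid with axis $K_1$. The only conjugacy classes of 3-braids closing to the right-handed trefoil are $\sigma_1^3\sigma_2^{\pm1}$ [BM].

By Morton's formula [Mo], $\Delta_L$ is the characteristic polynomial of the reduced Burau matrix. The determinant of that matrix is $(-y)^e$, where $e$ is the exponent sum. Hence $|e|=c_2-c_0=4$, and the braid is $\sigma_1^3\sigma_2$.

### A genus one fibration for n ≥ 4

Let $E$ be the exterior of $L$. Identify $H_1(E)$ with $\mathbb Z^2$ using the meridians. The Newton polygon of $\Delta_L$ is the parallelogram spanned by the independent vectors
$$a=(1,2),\qquad b=(n-2,n-1).$$
By (F3), the Thurston norm of $\psi\in H^1(E)$ is
$$|\psi(a)|+|\psi(b)|.\tag{5}$$
This norm is nondegenerate. So $E$ contains no annulus joining essential curves on its two boundary tori.

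Reverse $K_1$. The Seifert class becomes $\varphi=(-1,1)$, and the Poincaré polynomial in the total Alexander grading is $\doteq(1+t)^2(1+(n-2)t+t^2)$. By (F3), this oriented link is fibred, with fibre a torus with two boundary components.

Regard the monodromy as a homeomorphism $f$ of the torus fixing two marked points $p_1,p_2$, corresponding to $K_1,K_2$. Let $B\in SL_2(\mathbb Z)$ be its action on the homology of the closed torus. The one-variable Alexander polynomial is $\doteq(t-1)\det(t-B)$, and it is also $\doteq(t-1)\Delta_L(t^{-1},t)$. Hence
$$\det(t-B)=t^2+(n-2)t+1.\tag{6}$$

Apply the Nielsen–Thurston classification to the marked torus. The map $f$ is not periodic. If it were, $E$ would be Seifert fibred, with a vertical annulus joining its boundary tori.

**Lemma 7.** *If $f$ is reducible, then $n=4$, and $L$ consists of the $(2,1)$- and $(2,3)$-cables of the two components of a Hopf link.*

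This is one of the cabled Hopf links in [HN, §4].

*Proof.* A separating reducing curve would cut off an invariant pair of pants containing both boundary components of the fibre. The monodromy on it would be isotopic to the identity, giving a forbidden annulus.

So the reducing curves are essential and parallel in the torus, and $B$ has an eigenvalue $\pm1$. By (6), $n=4$ and the eigenvalue is $-1$. A reducing curve mapped to itself would be reversed, and would sweep out a Klein bottle in $S^3$. Hence there are exactly two curves, and $f$ exchanges them.

They cut the fibre into two invariant pairs of pants. So $E=C_1\cup_\Theta C_2$, where $\Theta$ is a torus and $C_i$ is Seifert fibred over an annulus with one exceptional fibre of order two. Let $V_i=C_i\cup\nu(K_i)$ be the two sides of $\Theta$ in $S^3$.

The exteriors of the unknot and the trefoil contain no essential tori. In each $C_i$, the torus $\Theta$ is incompressible and is not parallel to $\partial\nu(K_i)$. So $\Theta$ compresses in both $V_1$ and $V_2$, and both are solid tori.

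The Seifert fibration of $C_i$ extends over $V_i$, since otherwise $V_i$ would have an $\mathbb{RP}^3$ summand. A solid torus has at most one exceptional fibre. So $K_i$ is a regular fibre, that is, a $(2,r_i)$-cable of the core of $V_i$.

The knot types give $r_1=\pm1$ and $r_2=3$. The formula for the Alexander polynomial of a graph link [EN, Theorem 12.1] gives
$$\Delta_L\doteq(1+x^{r_1}y^2)(1+x^2y^3).$$
Comparison with $(*)$ gives $r_1=1$. ∎

**Lemma 8.** *If $f$ is pseudo-Anosov, then it is conjugate to the linear Anosov map $B$, and $n\ge5$.*

*Proof.* By (5), the fibred cone containing $\varphi$ is $\{\psi:\psi(a)>0,\ \psi(b)>0\}$. Fried's theorem says that every class in this cone is positive on every closed orbit of the suspension flow ([Fr]; see the appendix of [La] for manifolds with boundary). So every closed orbit has homology class in $\mathbb R_{\ge0}a+\mathbb R_{\ge0}b$.

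The orbit of an unmarked fixed point has $\varphi=1$. Since $\varphi(a)=\varphi(b)=1$, its class is one of the $n-2$ lattice points on the segment $[a,b]$.

On the closed torus, $f$ has $|\det(1-B)|=n$ Nielsen classes of nonzero index. Their orbits represent distinct homology classes in the closed mapping torus.

Suppose a marked point is one-pronged. Its fixed point index is then zero, so it cannot form one of these classes by itself. Hence at least $n-1$ of the classes contain an unmarked fixed point. This gives $n-1$ distinct classes in $H_1(E)$ on the segment $[a,b]$, a contradiction.

So there are no one-pronged points. By the Euler–Poincaré formula on the torus, the invariant foliations have no singularities. Thus $f$ is conjugate to a linear Anosov map, and $n-2=|\mathrm{tr}\,B|>2$. ∎

Lemmas 7 and 8 settle $n=4$. For $n\ge5$ they show that $f$ is pseudo-Anosov, so $L$ is hyperbolic by Thurston's theorem. In particular, $P_n$ is hyperbolic for $n\ge5$.

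### Uniqueness for n ≥ 5

Take $f=B$, with $p_2$ at the origin. The fibre meets $\partial\nu(K_1)$ in the class $\sigma=\lambda_1+n\mu_1$, for suitable orientations of the longitude and meridian. Surgery on the unknot $K_1$ along $\sigma$ gives a lens space $Y\cong L(n,1)$.

In $Y$, the knot $K_2$ is a genus one fibred knot with monodromy $B$. The surgery core $Z$ is the orbit of the fixed point $p_1$. It is also the core of a Heegaard solid torus of $Y$.

We use two facts about $L(n,1)$, for $n\ge5$.

1. It contains exactly two genus one fibred knots up to homeomorphism [Ba]. They are the bindings of the positive and negative Hopf stabilizations of its annulus open book. Their monodromies have traces $2-n$ and $2+n$.
2. Its Heegaard torus is unique up to isotopy [Bo]. The cores of the two solid tori of $L(n,1)$ are homologous up to sign. So all cores of Heegaard solid tori are homologous up to sign.

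Let $L'$ be another link satisfying $(*)$, with corresponding data $Y',K_2',B',Z'$. By (6) and fact 1, there is a homeomorphism $g:(Y,K_2)\to(Y',K_2')$.

The two knot exteriors are once-punctured torus bundles with $b_1=1$, so their fibrations are unique. We may therefore isotope $g$ so that on the exteriors it is induced by an element of $GL_2(\mathbb Z)$ conjugating $B$ to $(B')^{\pm1}$. Then $g(Z)$ is the orbit of a nonzero fixed point of $B'$. Orient all orbits by the flow. Fact 2 gives
$$[g(Z)]=\pm[Z']\in H_1(Y').$$

The meridian of $K_2'$ meets the fibre once. So the fibre induces an isomorphism $\mathrm{coker}(B'-1)\cong H_1(Y')$. This has two consequences.

First, distinct nonzero fixed points of $B'$ have orbits in distinct classes of $H_1(Y')$. Indeed, they lie in distinct Nielsen classes, so their orbits differ by a nonzero element of $\mathrm{coker}(B'-1)$.

Second, the fibrewise involution $-I$ preserves all boundary slopes, so it extends over $Y'$. It permutes the oriented orbits and acts as $-1$ on $H_1(Y')$.

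After composing $g$ with this involution if necessary, we therefore have $g(Z)=Z'$.

Thus $g$ gives a homeomorphism of link exteriors preserving the slopes $\mu_2$ and $\sigma$. It also preserves the slope $\lambda_1$, which bounds a disc in the solid torus $Y\setminus\nu(Z)$. Write $g(\sigma)=\epsilon\sigma'$ and $g(\lambda_1)=\epsilon'\lambda_1'$, with $\epsilon,\epsilon'\in\{\pm1\}$. Then
$$n\,g(\mu_1)=\epsilon n\,\mu_1'+(\epsilon-\epsilon')\lambda_1'.$$
Since $n>2$, this forces $\epsilon=\epsilon'$ and $g(\mu_1)=\pm\mu_1'$.

So the homeomorphism of exteriors extends to a homeomorphism $(S^3,L)\to(S^3,L')$. It carries a right-handed trefoil to a right-handed trefoil, so it preserves the orientation of $S^3$. Hence $L$ and $L'$ are isotopic as unoriented links. This proves Theorem B. ∎
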